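\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Spectral gaps in planar media of low contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
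We determine, up to logarithms, the widest spectral gap that a potential of sup norm $\eps$ can open at a given positive energy in the plane. Its length is $\eps^{4/3}$. The same law holds for the TM band gaps of two-dimensional photonic crystals of small contrast, where the exponent had been predicted on heuristic grounds.
\end{abstract}
\maketitle

\section{Introduction}

A photonic crystal is a dielectric with a periodic refractive index. Light whose frequency lies in a band gap cannot cross it in any direction. The classical existence proofs for such gaps use a high contrast between the materials \cite{FK}, as do the recent examples with infinitely many gaps \cite{AGQ}. Polymers and glasses offer only a small contrast, and one would like to know how wide a gap can then be.

In one dimension a modulation of size $\eps$ opens a gap of order $\eps$. In the plane a single grating reflects only a narrow range of directions, and on a fixed lattice the high bands overlap \cite{DT}. Gaps do occur for arbitrarily small $\eps$ if the period may grow. This follows from the construction of Cantor spectra in \cite{DFG}, which does not estimate their length in terms of $\eps$. Numerical work favours structures with many Bragg peaks on a circle \cite{RJCTS,CSM} (see \cite{It} for three dimensions).

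Maiwald, Sommer, Schulz, Eich and Petrov \cite{M1} (see also \cite{M2}) predicted that, at index contrast $\delta$, a superposition of about $\delta^{-2/3}$ gratings has a gap of relative width proportional to $\delta^{4/3}$. Their argument keeps at most two gratings at a time, and in their simulations the gap disappears earlier than predicted as the number of gratings grows. To our knowledge it has remained open whether true gaps of this size exist, and whether some other medium does better. The only general upper bound we are aware of is the trivial one, linear in the contrast.

We answer both questions for scalar waves, which include the TM polarization.

\subsection{Setting and main results}
For a bounded real function $V$ we consider $-\Delta+V$ in $L^2(\R^2)$. By scaling it suffices to look at the energy $1$. Our first result says that gaps of the predicted order exist.

\begin{theorem}\label{thm1}
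There is a constant $C$ such that for every sufficiently small $\eps>0$ there is a real trigonometric polynomial $V$, periodic with respect to a square lattice, with $\|V\|_\infty\le\eps$ and
\[
\dist\big(1,\sigma(-\Delta+V)\big)\ge \eps^{4/3}|\log\eps|^{-C}.
\]
\end{theorem}

\noindent{\bf Remark.} Our potential is not the quasicrystal of \cite{M1}, and we make no claim about that structure. We have not tried to optimize $C$, which is large. The TE polarization and the three-dimensional problem are not treated.

\medskip
The second result says that no medium, periodic or not, has a better exponent.

\begin{theorem}\label{thm2}
There is a constant $C$ such that for every sufficiently small $\eps>0$ and every measurable real $V$ with $\|V\|_\infty\le\eps$,
\[
\dist\big(1,\sigma(-\Delta+V)\big)\le \eps^{4/3}|\log\eps|^{C}.
\]
\end{theorem}

Equivalently, among potentials with $\|V\|_\infty\le1$, the longest gap containing a large energy $E$ has length $E^{-1/3}$ up to powers of $\log E$.

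The squared TM frequencies of a medium of refractive index $n(x)$ form the spectrum of $-n^{-2}\Delta$ in $L^2(\R^2,n^2dx)$. Let $W(\delta)$ be the supremum of $1-\omega_-/\omega_+$ over all gaps $(\omega_-^2,\omega_+^2)$ of all media with $1\le n\le1+\delta$.

\begin{corollary}
For small $\delta$ we have $\delta^{4/3}|\log\delta|^{-C}\le W(\delta)\le\delta^{4/3}|\log\delta|^{C}$. The lower bound is attained by periodic media in which $n$ takes only the values $1$ and $1+\delta$.
\end{corollary}
\begin{proof}
The distance from $\omega^2$ to the TM spectrum is comparable to $\dist(0,\sigma(-\Delta-\omega^2n^2))$. Scaling $\omega$ to $1$ and applying Theorem \ref{thm2} to $V=1-n^2$ gives the upper bound. For the lower bound let $(1+\eps)/(1-\eps)=(1+\delta)^2$. The potential of Theorem \ref{thm1} is a weak-$*$ limit of potentials $V'$ with the same period and values $\pm\eps$. As operators from $H^1$ to $H^{-1}$ of the torus these converge in norm, so half of the gap survives in all Bloch fibers for a suitable $V'$. Take $n^2=(1-V')/(1-\eps)$.
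\end{proof}

Sections \ref{sec2} and \ref{sec3} contain the proofs of the two theorems and are independent of each other. Some elementary facts about circles are collected in the appendix.

\section{Proof of Theorem \ref{thm1}}\label{sec2}

We write $\xi(k)=|k|^2-1$ and $k_\theta=(\cos\theta,\sin\theta)$. The letters $c,C$ denote positive absolute constants, and $X\lesssim Y$ means $X\le CL^CY$. In this section $N$ is a large multiple of $4$, $L=\log N$, $a=2\pi/N$ and $\tau=L^{-\nu}$. No constant depends on $\nu$. We fix $\nu$ so large that all quantities shown below to be $\lesssim\tau$ tend to zero as $N\to\infty$. Put
\begin{gather*}
h=\tau^4a,\qquad m=h^2,\qquad \eta=\tau^{14}a^2,\qquad w=\eta/L^3,\qquad \Gamma=\eta a/h,\\
d_0=\tau^{-15},\qquad \Xi=\tau^{-20}a^2,\qquad\Theta=\tau^{-25}a,\qquad \Phi=\tau^{-1000}a .
\end{gather*}
Note that $m^2/a^2=\tau^2\eta$ and $\Gamma=\tau^2m=\tau^{-4}\eta$. Any positive power of $a$ is smaller than any power of $\tau$. We therefore disregard errors $O(a^{9/4})$ in matrix elements; no row will contain more than a power of $1/\tau$ of them.

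We use the Feshbach formula in the following form.
\begin{itemize}
\item[(F)] Let $H=D+B$ be self-adjoint, and let $P$ be an orthogonal projection commuting with $D$, with $|D|\ge\Delta$ on the range of $1-P$. If $g\le\Delta$ and $\|B\|^2=o(g\Delta)$, then $H$ has an inverse of norm $O(1/g)$ if and only if $PHP$ has one on the range of $P$.
\end{itemize}
Indeed, the Schur complement of $H$ differs from $PHP$ by at most $2\|B\|^2/\Delta$.

\subsection{The free model and proof of Theorem \ref{thm1}}
The potential has three parts. Sparse Bragg gratings $V_B$ remove $N$ short arcs of the circle $\xi=0$. A Gaussian field $W$ couples the rest of the circle to the gapped states on these arcs. At second order this produces an operator $K$ which need not be a potential, much as the mediators of \cite{KKR} produce many-body interactions. We use $K$ to replace the circle by straight pieces and to give each piece a Dirac mass. There remain $N$ mutually resonant corners, where a discrete Hilbert transform opens the gap. Its long-range part is the third potential $V_H$. The two main steps are Lemmas \ref{lemK} and \ref{lemW}, which are proved in the next two subsections.

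Let $\Lambda=N^{-20}\Z^2$. We work on the torus with dual lattice $\Lambda$ and compress all operators to $\cH=\ell^2(\Lambda\cap\{|k|\le10\})$. Functions of $k$ are diagonal matrices, and $e^{iq\cdot x}$ is the shift by $q$.

For $j\in\Z_N$ let the \emph{corner} $c_j$ be a point of $N^{-10}\Z^2$ nearest to $k_{ja}$, with $c_{j+N/2}=-c_j$. Let the \emph{axis} $e_j$ be the unit vector along $c_j+c_{j+1}$. The points of $\Lambda$ are $CN^{-10}$-dense on the lines $\R e_j$ and $\R e_j^\perp$. Frequencies on these lines are tacitly rounded to such points, symmetrically under $q\mapsto-q$.

The points $v_j=(-1)^jc_j$ also enumerate the corners. Define
\[
A_{jl}=\frac1N\sum_{n\in\Z_N}\sgn(\cos na)\,e^{ind a},\qquad d=j-l\in(-N/2,N/2],
\]
with $\sgn0=0$. Thus $A_{jl}=\frac2N\sin(\frac{\pi d}2)\cot(\frac{da}2)$ for odd $d$, and $A_{jl}=0$ for even $d$. Given signs $\varsigma_j=\varsigma_{j+N/2}\in\{\pm1\}$, let $V_0=V_B+V_H$, where
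\[
V_B=m\sum_j\varsigma_je^{2ie_j\cdot x},\qquad
V_H=\frac w2\sum_{d_0\le|j-l|\le N/2-d_0}\varsigma_j\varsigma_lA_{jl}\,e^{i(v_j-v_l)\cdot x}.
\]
Both are real. Each frequency of $V_H$ occurs twice in the sum.

Let $\cL=\{|\xi|\le a^2/100\}$, $P=\id_\cL$ and $\cZ=\{|\xi|\le\Xi\}$. We divide momentum space into
\[
\cA=\{k\in\cZ:\ |k\cdot e_j^\perp|\le h/2\text{ for some }j\},\qquad \cT=\cZ\setminus\cA,\qquad \cF=\{|\xi|>\Xi\}.
\]
Put $H_1=\xi+PV_BP$. If $k$ and $k-2e_j$ lie in $\cL$, then $|k-e_j|\le a/10$. Hence $H_1$ is a direct sum of scalars and of $2\times2$ blocks on pairs $u\pm e_j$. The eigenvalues of such a block are
\begin{equation}\label{block}
|u|^2\pm\sqrt{\zeta^2+m^2},\qquad \zeta=2e_j\cdot u .
\end{equation}
In particular $H_1$ commutes with $P$, $\id_\cA$, $\id_\cT$ and $\id_\cF$, and $|H_1|\ge c(|\xi|+m)$ on $\cA\cup\cF$. We use the weights
\[
\Omega=|H_1|+\eta,\qquad\omega=|\xi|+a^2,\qquad
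M=\begin{cases}\eta&\text{on }\cT\cap\cL,\\ \tau m&\text{on the rest of }\cZ,\\ \tau^{20}|\xi|&\text{on }\cF.\end{cases}
\]
They satisfy $c\tau^{29}\omega\le M\le C\Omega$.

A finite family $(\varphi_b)_{b\in\Lambda}$ of real functions on $\R/2\pi\Z$ is called \emph{admissible} if it has the following properties.
\begin{itemize}
\item[(K1)] Each $\varphi_b$ is $Ca$-Lipschitz, and either $b=0$ or $|b|\ge h$. On an arc of length $a$ all but $C\tau^{-15}$ of the $\varphi_b$ vanish.
\item[(K2)] $\varphi_{-b}(\theta+\pi)=\varphi_b(\theta)$. Moreover $\varphi_{-b}(\arg(k+b))=\varphi_b(\arg k)+O(a^{9/4})$ whenever $|\xi(k)|,|\xi(k+b)|\le a^{3/2}$.
\item[(K3)] The shifts $b$ fall into classes indexed by $1\le d<d_0$, and $\sum|\varphi_b|\le C\eta/d$ over class $d$. If $b$ has class $d$ and $\varphi_b(\theta)\ne0$, then $k_\theta+b\in\cZ$, and the lines spanned by $k_\theta$ and $k_\theta+b$ make an angle $da+O(a)$.
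\end{itemize}

\begin{lemma}\label{lemK}
For any choice of signs there are an admissible family and a self-adjoint operator $K$ acting in $\cT\cap\cL$, whose matrix element from $k\in\cL$ to $k+b\in\cL$ is $\varphi_b(\arg k)$, such that $H_*=\xi+V_0+K$ is invertible. Its inverse $G$ satisfies $\|\Omega^{1/2}G\Omega^{1/2}\|\lesssim1$.
\end{lemma}

For a centered Gaussian matrix $Y$ put $\sigma_Y^2=\|\E Y^2\|$ and $v_Y^2=\sup_{\|B\|_{\rm HS}\le1}\E|\Tr YB|^2$.

\begin{lemma}\label{lemW}
There are a constant $0\le\eta_0\lesssim\eta$ and a real centered Gaussian trigonometric polynomial $W$, with frequencies in $\Lambda\cap\{|q|\le3\}$, with the following properties. Here $\cS(B)=\E\,WBW$.
\begin{itemize}
\item[(i)] $\E W(x)^2\lesssim\eta\Phi$.
\item[(ii)] $\pm(\cS(G)+K+\eta_0)\lesssim\tau M$ and $\cS(GMG)\lesssim\tau M$.
\item[(iii)] The matrix $Y=\omega^{-1/2}W\omega^{-1/2}$ has $\sigma_Y\le1$ and $v_Y\le\tau^{500}$.
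\end{itemize}
\end{lemma}

We also need a theorem of Bandeira, Boedihardjo and van Handel \cite[Section 2.1]{BBH}. Let $Y=\sum g_iY_i$, with independent standard Gaussians $g_i$, and let $Y_0,Y_1,\dots$ be self-adjoint $n\times n$ matrices. Let $(s_i)$ be a free semicircular family. Then, with probability at least $1-e^{-t^2}$, the spectrum of $Y_0+Y$ lies within distance
\begin{equation}\label{bbh}
C\big((v_Y\sigma_Y)^{1/2}(\log n)^{3/4}+v_Yt\big)
\end{equation}
of the spectrum of $Y_0\otimes1+\sum Y_i\otimes s_i$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $V=V_0+W-\eta_0$ and write $W=\sum g_iW_i$. We realize $s_i=l_i+l_i^*$ on the full Fock space, where $l_i^*l_j=\delta_{ij}$, and factorize as in \cite{Le}. The operator $\cC=\sum W_i\otimes l_i$ satisfies $\cC^*B\cC=\cS(B)$ for every matrix $B$. Therefore
\[
X:=\xi+V_0-\eta_0+\cC+\cC^*=(1+\cC^*G)H_*(1+G\cC)-(\cS(G)+K+\eta_0).
\]
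By Lemma \ref{lemW}(ii), $\|M^{1/2}G\cC M^{-1/2}\|^2\lesssim\tau$. So the product on the right has an inverse $G'$, and Lemma \ref{lemK} gives $\|M^{1/2}G'M^{1/2}\|\lesssim1$. Using (ii) again and a Neumann series, we find that $X$ is invertible and $\|M^{1/2}X^{-1}M^{1/2}\|\lesssim1$. Hence $\omega^{-1/2}X\omega^{-1/2}$ has no spectrum in $[-2\tau^{30},2\tau^{30}]$. By (iii) and \eqref{bbh} with $t=2$, with probability at least $3/4$ the compression of $\xi+V$ to $\cH$ has an inverse of norm at most $\tau^{-30}a^{-2}$.

By Bernstein's inequality, the sup norms of our potentials are controlled by their values at $CN^{40}$ points. Choose the signs at random. For fixed odd $d$ and fixed parity of $j$, the products $\varsigma_j\varsigma_{j+d}$, $j\in\Z_{N/2}$, are independent, and $|A_{j,j+d}|\le1/|d|$. Hoeffding's inequality and a union bound give signs with $\|V_0\|_\infty\lesssim m\sqrt N$. Fix such signs. By (i), $\|W\|_\infty\lesssim\sqrt{\eta\Phi}$ with probability at least $3/4$. Thus some realization satisfies both the bound on the inverse and
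\[
\|V\|_\infty\le\tau^{-500}a^{3/2}.
\]

Since $\|V\|_\infty^2=o(\tau^{30}a^2)$, (F) removes the restriction $|k|\le10$. The other Bloch fibers have quasimomenta $O(N^{-20})$, so they are relatively bounded perturbations of that size. Hence $\dist(1,\sigma(-\Delta+V))\ge c\tau^{30}a^2$. It remains to take the smallest $N$ with $\tau^{-500}a^{3/2}\le\eps$.
\end{proof}

\subsection{Analysis of the model operator}
Here we prove Lemma \ref{lemK}. Put $p_*=\sin(a/2)$ and $r=\eta/(10a)$. We start with two matrix lemmas. The first is a Feshbach reduction to $2\times2$ massive Dirac matrices, of the kind used for periodic Dirac operators in \cite{BCS}.

\begin{lemma}\label{dirac}
Let $\lambda\ge m+\eta/2$ and $z=\sqrt{\lambda^2-m^2}$. On sequences indexed by $(\pm,\zeta)$, let
\[
D_\lambda=\begin{pmatrix}\lambda+\zeta&\varsigma m\\ \varsigma m&\lambda-\zeta\end{pmatrix},\qquad\varsigma=\pm1,
\]
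and let the self-adjoint operator $J$ couple $(+,\zeta)$ with $(-,\zeta+2z)$, with coefficient $w$. Then $\|(D_\lambda+J)^{-1}\|\le C/w$.
\end{lemma}
\begin{proof}
Let $E(\zeta)=\lambda-\sqrt{\zeta^2+m^2}$ be the lower eigenvalue. Project onto its eigenvectors with $\zeta=\pm z+t$, where $|t|\le\eta\lambda/(4z)\le z/2$. There $|E'|$ is comparable to $z/\lambda$. So $|D_\lambda|\ge c\eta$ on the complement, and (F) applies.

The compression splits into $2\times2$ blocks with diagonal entries $E(-z+t)$ and $E(z+t)$. These have opposite signs and comparable moduli. The eigenvector has a $+$ component of modulus at least $2^{-1/2}$ for $\zeta<0$, and such a $-$ component for $\zeta>0$. Hence the off-diagonal entry has modulus between $w/2$ and $w$, and both eigenvalues of the block have modulus at least $cw$.
\end{proof}

The second lemma concerns the $N$ points $v_j+\kappa$. Its mechanism is that of a Dirac mass which changes sign \cite{JR}.

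\begin{lemma}\label{corner}
Let $T={\rm diag}(2v_j\cdot\kappa)$, $s=|\kappa|$ and $E_0=(w^2+4s^2p_*^2)^{1/2}$.
\begin{itemize}
\item[(a)] $T+wA$ has no eigenvalue in $(-E_0,-E_0+w/4)$.
\item[(b)] Let $r\le s\le3r$. There is a $j$ with $T_j,T_{j+1}\le0$. Let $A'$ be real symmetric, with entries bounded in modulus by those of $A$, and with $A'_{j,j+1}=A_{j,j+1}$. If $|\delta|\le w/4$, then $T+2sp_*+\delta+wA'$ has an inverse of norm at most $C/w$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) We may assume $s>0$. Since $(1+N/2)^2\equiv1$ modulo $N$, the vectors $(e^{in(1+N/2)ja})_j$, $n\in\Z_N$, form a basis. In it $T+wA$ is a periodic Jacobi matrix, with off-diagonal entries $se^{\pm i\arg\kappa}$ and diagonal entries $w(-1)^n\sgn\cos na$. Its eigenvalues $E$ satisfy $|\Delta(E)|\le2$, where $\Delta$ is the trace of the monodromy matrix for $\arg\kappa=0$. Write
\[
E^2=w^2+4s^2\sin^2\gamma,\quad x_\pm=\frac{E\pm w}s,\quad u=\frac{\sin(N\gamma/2)}{\sin2\gamma},\quad u'=\frac{\sin((N/2-2)\gamma)}{\sin2\gamma}.
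\]
The diagonal vanishes at $n=\pm N/4$ and alternates on the two strings in between. By induction on the length, the transfer matrices of these strings are, up to a common sign,
\[
\begin{pmatrix}x_\pm u&u'-u\\ u-u'&x_\mp u'\end{pmatrix}.
\]
They have determinant one. Inserting $\left(\begin{smallmatrix}E/s&-1\\1&0\end{smallmatrix}\right)$ at the two remaining sites, we obtain
\[
\Delta(E)=2-(EU/s)^2,\qquad U=\sin(N\gamma/2)/\sin\gamma .
\]
So it suffices to show that $|E|U>2s$ when $E_0-w/4<|E|<E_0$.

In this range $\sin^2\gamma<p_*^2$. As $U$ is a decreasing function of $\sin^2\gamma\in(-\infty,p_*^2]$, we have $U\ge1/p_*$. If $2sp_*\le w$, then $|E|>2sp_*$ and we are done. Otherwise $|E|>w$, so we may take $0<\gamma<a/2$. The product formula for $\cos(N\gamma/2)$ as a polynomial in $\sin^2\gamma$ gives
\[
0\le\cos(N\gamma/2)\le1-\frac{\sin^2\gamma}{p_*^2}=\frac{E_0^2-E^2}{4s^2p_*^2}<\frac w{E_0}.
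\]
Thus $E^2\sin^2(N\gamma/2)>E^2-w^2=4s^2\sin^2\gamma$, as required.

(b) We have $T_l=2s(-1)^l\cos(la-\arg\kappa)$. The cosine has two zeros. The two indices $j,j+1$ adjacent to one of them have $T_l\le0$, and those adjacent to the other have $T_l\ge0$. All remaining indices have $|T_l|\ge2s\sin a$. So $|T_l+2sp_*|\ge sa/2\ge\eta/20$ for $l\ne j,j+1$. Since $\|wA'\|\le CwL$, (F) reduces the claim to the pair $j,j+1$. There $T_j+T_{j+1}=-4sp_*(1+O(a^2))$. Hence the eigenvalues are $\delta\pm(y^2+w^2A_{j,j+1}^2)^{1/2}$ for some real $y$, and $|A_{j,j+1}|\ge1/2$.
\end{proof}

The next lemma bounds the non-resonant part $R=V_0-PV_0P$.

\begin{lemma}\label{cross}
We have $\|\Omega^{-1/2}R\,\Omega^{-1/2}\|\lesssim\tau$ and $\|\Omega^{-1/2}R\,\Omega^{-1/2}\id_\cF\|\lesssim\tau^6$.
\end{lemma}
\begin{proof}
We claim that for $a^2\le y\le1$
\begin{equation}\label{rows}
\sup_k\sum_q\frac{|\hat V_0(q)|}{|\xi(k+q)|+y}\lesssim\frac m{a\sqrt y}.
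\end{equation}
By Lemma \ref{app}(a) and comparison with an integral,
\[
\sum_{j\in\Z_N}\frac1{|\alpha+B\cos(ja-\vartheta)|+y}\lesssim\frac1y+\frac1{a\sqrt{By}}.
\]
Consider $V_B$, or the terms of $V_H$ with a fixed $d$, $|d|\le N/10$. Their frequencies are equally spaced on a circle of radius at least $1.9$. So either $|k|\le1/2$ and $\xi(k+q)\ge c$, or the last bound applies with $B\ge1$. This proves \eqref{rows} for these terms. The terms with $|d|>N/10$ have amplitude at most $Cw/N$. For them we first sum over $l$, with $B=2|k+v_j|$. For the $j$ with the smallest $B$ we use the trivial bound $N/y$. For the others, $\sum_jB^{-1/2}\le CN$. This proves \eqref{rows}.

By the Cauchy--Schwarz inequality, \eqref{rows} implies
\[
\|(|\xi|+y)^{-1/2}R\,(|\xi|+y')^{-1/2}\|^2\lesssim m^2a^{-2}(yy')^{-1/2}.
\]
Now $\Omega\ge c\tau^{14}\omega$ everywhere, $\Omega\ge c\omega$ outside $\cL$, and $\Omega\ge c(|\xi|+\Xi)$ on $\cF$. Since $PRP=0$, the two claims follow with $y=a^2$ and $y'=a^2$ or $\Xi$.
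\end{proof}

\begin{proof}[Proof of Lemma \ref{lemK}]
We prescribe $PH_*P$ separately on the discs $|k-c_j|\le3r$ and on the rest of $\cL$.

\emph{The sectors.} The $j$-th sector consists of the points $k=(\pm1+\zeta/2)e_j+pe_j^\perp$ of $\cL$ with $|p|\le p_*$. There $\xi=p^2\pm\zeta+O(a^4)$, and $V_B$ couples $(+,\zeta,p)$ with $(-,\zeta,p)$. Outside the discs the $N/2$ sectors partition $\cL$.

Let $p_0=0$ and $p_n^2=m+(n-1)\eta$ for $1\le n\le n_*$, where $n_*$ is the last index with $p_n^2\le p_*^2-\eta$. Put $p_{n_*+1}=p_*$. Consecutive $p_n$ are at least $10r$ apart. We fold the $p$-axis as in \cite{CM}. For $1\le n\le n_*$ and $|t|\le r$, replace the basis vectors $\delta_{p_n+t}$ and $\delta_{-p_n+t}$ by
\[
\cos\alpha\,\delta_{p_n+t}+\sin\alpha\,\delta_{-p_n+t},\qquad \cos\alpha\,\delta_{-p_n+t}-\sin\alpha\,\delta_{p_n+t},\qquad\alpha=\tfrac\pi4(1-t/r).
\]
Assign the first to step $n$ and the second to step $n-1$. Assign every other $\delta_p$ to the step with $p_n\le|p|\le p_{n+1}$. Let $\Pi_n$ be the projection onto step $n$. Its matrix elements are $C/r$-Lipschitz in $p$.

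Define $\lambda_0=\min\{p^2,m-\eta/2\}$, which is constant on the first fold. Put $\lambda_n=m+(n-\frac12)\eta$ for $1\le n<n_*$, and $\lambda_{n_*}=p_*^2$. Let $J_0=0$. For $1\le n<n_*$ let $J_n$ be the operator of Lemma \ref{dirac} with $\lambda=\lambda_n$. Let $J_{n_*}$ couple $k$ with $k-c_j-c_{j+1}$, with coefficient $w\varsigma_j\varsigma_{j+1}A_{j,j+1}$. Outside the discs we take for $K$ the compression to $\cL$ of
\[
\sum_n\Pi_n(\lambda_n+J_n)-p^2 .
\]
The corresponding model is $\sum_n\Pi_n(D_{\lambda_n}+J_n)$, where $\zeta$ is unrestricted. In the last summand we replace $m$ by $0$, since $PV_BP$ vanishes there. That summand then consists of traceless $2\times2$ blocks whose off-diagonal entries have modulus at least $w/2$. For $n=0$ we have $|D_{\lambda_0}|\ge\eta/2$. Together with Lemma \ref{dirac} this shows that the model has an inverse of norm at most $C/w$. The discs meet only the last step, away from its fold, and $J_{n_*}$ leaves their union invariant. So we may remove them.

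\emph{The discs.} If $k,k+q\in\cL$ and $q=v_j-v_l$ is a frequency of $V_H$, then by Lemma \ref{app}(c) the point $k$ is within $Ca/d_0=o(r)$ of $v_l$ or $-v_j$. Thus $PV_HP$ acts only in the discs, where it couples points $v_j+\kappa$ with the same $\kappa$.

Let $\chi$ equal $1$ on $(-\infty,r]$, vanish on $[2r,\infty)$, and be linear in between. On the points $v_j+\kappa$, with $s=|\kappa|\le3r$, we give $K$ the diagonal entry
\[
2sp_*-s^2+\delta(s),\qquad\delta(s)=\chi(s)(E_0-2sp_*-w/8).
\]
For $|j-l|<d_0$ we let $K$ couple $v_j+\kappa$ with $v_l+\kappa$ through $w\varsigma_j\varsigma_lA_{jl}$ times a cutoff. The cutoff is $\chi(s)$ if $|j-l|\ge3$. If $l=j+1$ it is $\chi(|p|-p_*)$, where $p=(v_j+\kappa)\cdot e_j^\perp$.

Before compression to $\cL$, and after conjugation by the signs, the resulting model is $T+2sp_*+\delta(s)+wA'$. For $s\le r$ the matrix $A'$ differs from $A$ only in the entries with $|j-l|>N/2-d_0$, so $\|A'-A\|\le Cd_0^2/N^2$. Lemma \ref{corner}(a) then bounds the inverse by $C/w$. For $s\ge r$ we have $|\delta(s)|\le w/4$. The pair with $T_j,T_{j+1}\le0$ has $|p|\le p_*$, so its cutoff is $1$, and Lemma \ref{corner}(b) gives the same bound.

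\emph{Admissibility.} Each coefficient of $K$ is a function of $p$ or of $s$, of size at most $C\eta$ and with Lipschitz constant at most $C\eta/r=Ca$. The two prescriptions agree at $s=3r$ up to $O(a^3)$. On the set $|\xi|\le a^{3/2}$, both $p$ and $s$ are determined by $\arg k$ up to $O(a^{3/2})$. The operator $K$ is real, symmetric and invariant under $k\mapsto-k$, and $n_*\le\tau^{-14}$. This gives (K1) and (K2). The couplings of corners with $|j-l|=d\ge3$ form class $d$, and all other terms form class $1$. On the support of $\varphi_b$ we have $|\xi(k_\theta+b)|\le C(m+d_0\eta)\le\Xi$, so (K3) holds. Also $K$ vanishes on $\cA$.

\emph{Conclusion.} Each of the models differs from its kinetic part by $O(m)$, and the kinetic part has modulus at least $ca^2$ outside $\cL$. Since $m^2/a^2=o(w)$, (F) shows that $H_2=PH_*P+(1-P)\xi$ has an inverse of norm at most $C/w$. As $\|H_2-H_1\|\lesssim\eta$, we get $\Omega^2\lesssim H_2^2$, and hence $\Omega\lesssim|H_2|$. Finally $H_*=H_2+R$, so Lemma \ref{cross} and a Neumann series complete the proof.
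\end{proof}

\subsection{Analysis of the Gaussian potential}
Here we prove Lemma \ref{lemW}. Put
\[
\eta_0=\max_\theta\sum_b|\varphi_b(\theta)|,\qquad\gamma_0=\eta_0+\varphi_0-\sum_{b\ne0}|\varphi_b|\ge0,\qquad\gamma_b=\tfrac12|\varphi_b|\quad(b\ne0).
\]
Let $e(\theta)$ be the axis nearest to $k_{\theta+\Phi}$, and let $\ell=e(\theta)+p\,e(\theta)^\perp$ with $|p|\le h/4$. To the parameters $(b,\theta,p,\pm)$ we attach the function and the measure
\[
F=e^{\pm i\ell\cdot x}\big(e^{-ik_\theta\cdot x}+\sgn\varphi_b(\theta)\,e^{-i(k_\theta+b)\cdot x}\big),\qquad
d\varrho=\frac{2\Phi}{C_0}\,\gamma_b(\theta)\,d\theta\,\frac{2\,dp}h .
\]
For $b=0$ the second term of $F$ is omitted. We call $k_\theta$ and $k_\theta+b$ the \emph{base points} of $F$. The normalization is $C_0=-\int g_0(\zeta)\,d\zeta$, where
\[
g_0(\zeta)=\frac2h\int_{-h/4}^{h/4}g(p^2,\zeta)\,dp,\qquad g(y,\zeta)=\frac{2y}{y^2-\zeta^2-m^2\,\id_{y+|\zeta|\le a^2/100}}.
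\]
The function $-g_0$ is comparable to $m/(\zeta^2+m^2)$, so $c\le C_0\le C$.

By (K2) the family of the $F$, with its measure, is invariant under complex conjugation. Hence $\int\overline{F(x)}F(x')\,d\varrho$ is the covariance of a real Gaussian field $W$, and
\[
\cS(B)=\int F^*BF\,d\varrho .
\]
In $F$ we round $k_\theta$ and $\ell$ to $\Lambda$. This makes $W$ a trigonometric polynomial and moves momenta by $O(N^{-20})$, which is immaterial below. The total mass of $\varrho$ is $\lesssim\eta\Phi$, and this proves Lemma \ref{lemW}(i).

Let $S$ be the image of $\varrho$ under the frequencies $q=\pm\ell-k_*$, summed over the base points $k_*$. For a function $f\ge0$ of the momentum,
\begin{equation}\label{major}
\cS(f)\le2\,Sf,\qquad\text{where }(Sf)(k)=\int f(k+q)\,dS(q).
\end{equation}
By Lemma \ref{app}(c), for $k\in\cZ$ and $q=\pm\ell-k_*$,
\begin{equation}\label{dich}
\dist(k,\{k_*,\mp\ell\})\le C(|\xi(k+q)|+\Xi)/\Phi .
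\end{equation}
A point $k\in\cT$ has distance at least $h/4$ from $\pm\ell$. So if $k\in\cT$ and $k+q\in\cZ$, then $|k-k_*|\le C\Xi/\Phi$ and $k+q\in\cA$.

We also record the geometry near a base point. Let $k\in\cZ$ and $u=k-k_*$, with $|u|\le\Theta$. Put $k'=k_\theta+u$, which is $k$ or $k-b$. By (K3), $|\xi(k')|\le C\Theta^2$. Resolving $u$ along $k_\theta$ and $k_\theta^\perp$, we find
\begin{equation}\label{zeta}
\zeta:=2e(\theta)\cdot u=2\Phi(\theta_0-\theta)+O(\Theta|u|),\qquad|u|\le C(|\zeta|+\Theta^2)/\Phi,
\end{equation}
where $\theta_0=\arg k'+\xi(k')/(2\Phi)$.

Let $\mu$ be the diagonal of $\Omega^{-1}$. Since the blocks of $\Omega$ have size at most two, $\Omega^{-1}\le2\mu$.

\begin{lemma}\label{rates}
We have $S\mu\lesssim\Gamma+\tau^{900}|\xi|$ everywhere. On $\cT$ we have $S(\mu\id_\cT)=0$ and $S(\mu\id_\cA)\lesssim\eta$. Before rounding, $S$ has density $\lesssim\eta/h$.
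\end{lemma}
\begin{proof}
The map $(\theta,p)\mapsto q$ has Jacobian comparable to $\Phi$. By Lemma \ref{app}(c), $q$ determines the base point up to a twofold ambiguity and an error $C\Xi/\Phi$. By (K1)--(K3), the weights $\gamma_b$ of class $d$ with a base point in such a small disc add up to $\lesssim\eta/d$. Hence
\[
dS\lesssim\sum_{d<d_0}\frac\eta{dh}\,\id_{\cR_d}(q)\,dq,
\]
where $\cR_d$ is the union of the annuli $\big||q|^2-2\pm2\cos\Phi'\big|\le Ca\Phi$ with $\Phi'\in\{\Phi,\Phi\pm da\}$. This proves the last claim.

For the first claim we estimate $I=\int_{\cR_d}\mu(k+q)\,dq$. Suppose first that $|\xi(k)|\le c\Phi^2$. On each circle $|q|=t$ in $\cR_d$ we have $\xi(k+q)=\alpha+B\cos\vartheta$, where
\begin{equation}\label{disc}
B^2-\alpha^2=4t^2-(\xi(k)-t^2)^2
\end{equation}
is comparable to $\Phi^2$. Outside $\cL$ we have $\mu=(|\xi|+\eta)^{-1}$, so Lemma \ref{app}(a) bounds that part of $I$ by $\lesssim a$. Also by \eqref{disc}, the set $k+\cR_d$ meets only $O(1)$ sectors. The integral of $\mu$ over a sector is $\lesssim a$, because by \eqref{block} its $2\times2$ blocks contribute at most
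\[
C\sum_\pm\int_{|\zeta|\le a^2}\int\frac{dp\,d\zeta}{|p^2\pm\sqrt{\zeta^2+m^2}|+\eta}\lesssim\int_{|\zeta|\le a^2}\frac{d\zeta}{|\zeta|^{1/2}}\le Ca .
\]
So $I\lesssim a$ and $S\mu\lesssim\Gamma$.

For arbitrary $k$ we use $\mu\le C\tau^{-14}(|\xi|+\eta)^{-1}$. The small annuli lie in a disc of radius $2\Phi$ and contribute $\lesssim\tau^{-14}\Phi$. The large ones contribute $\lesssim\tau^{-14}a\Phi\eta^{-1/2}$, by Lemma \ref{app}(a) if $|k|\ge1/2$ and trivially otherwise. Thus $S\mu\lesssim\tau^{-11}a\Phi=\tau^{989}\Phi^2$, which suffices when $|\xi(k)|\ge c\Phi^2$.

The statements on $\cT$ follow from \eqref{dich} and \eqref{zeta}. Indeed, $\mu\le C/(|\zeta|+m)$ on $\cA$, and the weights with a base point within $C\Xi/\Phi$ of $k$ add up to $\lesssim\eta$.
\end{proof}

Let $G_1=H_1^{-1}\id_{\cA\cup\cF}$. The next lemma shows that $W$ reproduces $K$.

\begin{lemma}\label{synth}
For $k\in\cT\cap\cL$ and $k+b\in\cZ$, the matrix element of $\cS(G_1)$ from $k$ to $k+b$ is
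\[
-\varphi_b(\arg k)-\eta_0\delta_{b0}+O(\tau^{100}\eta).
\]
Each row and column of this block has at most $C\tau^{-40}$ non-zero elements.
\end{lemma}
\begin{proof}
The off-diagonal part of $G_1$ does not contribute. Indeed, it acts on $k-k_*\pm\ell$ only if $|k-k_*|\le C\Xi/\Phi$. The final momentum is then equally close to a base point shifted by $\mp2e(\theta)$, and there $\xi\ge c\Phi^2$.

Let $\bar g_\theta(u)$ be the average over $p$ of the sum of the diagonal entries of $G_1$ at $u+\ell$ and $u-\ell$. Each base point $k_*$ contributes $\bar g_\theta(k-k_*)$ to the diagonal element at $k$. If $k_*'$ is the other base point, it also contributes $\sgn\varphi_b(\theta)\,\bar g_\theta(k-k_*)$ to the element from $k$ to $k+k_*'-k_*$. If the latter point lies in $\cZ$, then Lemma \ref{app}(c) and (K3) show that $k$ is within $C(\Xi/h+d_0a)\le\Theta$ of $\pm k_*$. With (K1) this proves the last assertion. We now distinguish three ranges.

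\emph{The range $|k-k_*|\le\Theta$.} We use the notation of \eqref{zeta}. By \eqref{dich} the points $u\pm\ell$ are not in $\cT$. After changing $p$ to $-p$ in the second of them, they form one of the pairs in \eqref{block}. So $\bar g_\theta(u)$ is the average of $g(|u+pe(\theta)^\perp|^2,\zeta)$.

For $|\zeta|\ge\tau^{-200}a^2$ this is $O(m\zeta^{-2}+\Phi^{-2})$, whose integral against $\Phi\,d\theta$ is $O(\tau^{208})$. For $|\zeta|\le\tau^{-200}a^2$ we have $|u|\le C\tau^{800}a$. There the two arguments of $g$ are $p^2$ and $2\Phi(\theta_0-\theta)$ up to $O(\tau^{775}a^2)$, and $\theta=\arg k'+O(\tau^{800}a)$. Therefore, for $\varphi=\gamma_b$ or $\varphi=\varphi_b/2$,
\[
\frac{2\Phi}{C_0}\int_{|u|\le\Theta}\varphi(\theta)\,\bar g_\theta(u)\,d\theta=-\varphi(\arg k')+O(\tau^{200}\eta).
\]
By (K2), each of the families $b$ and $-b$ gives $-\varphi_b(\arg k)/2$ to the element from $k$ to $k+b$. The diagonal element receives $-\gamma_0-\sum_{b\ne0}|\varphi_b|=-\eta_0-\varphi_0$. These are the main terms.

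\emph{The range $|k+k_*|\le\Theta$.} Here $\xi(k-k_*\pm\ell)\ge c\Phi^2$, so the contribution is $\lesssim\eta\Theta/\Phi$.

\emph{The remaining range.} Only the diagonal element is concerned. We group each $F$ with its complex conjugate, and obtain the sum
\[
\sum_{\pm,\pm}\frac1{\xi(k\pm k_*\pm\ell)} .
\]
By \eqref{dich} all four denominators have modulus at least $c\Phi h$. Moving $k$, $k_*$ and $\ell$ onto the unit circle changes each by $O(\Xi)$, and then the sum vanishes by Lemma \ref{app}(d). So this range contributes at most $C\Xi(\Phi h)^{-1}S\mu\lesssim\tau^{900}\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemW}]
It remains to prove (ii) and (iii). The operators $K$ and $PV_HP$ vanish on $\cA\cup\cF$. Hence $H_*G_1=1-U$ with $U=\id_\cT-RG_1$, and
\[
G=G_1+GU=G_1-G_1RG_1+U^*GU .
\]
Let $\mu'=\mu\,(\id_\cT+\tau\id_\cA+\tau^6\id_\cF)$. We have $|G_1|\le C\Omega^{-1}$ and $G_1MG_1\le C\mu'$. Lemma \ref{cross} gives $\pm G_1RG_1\lesssim\mu'$ and $U^*\Omega^{-1}U\lesssim\mu'$. With Lemma \ref{lemK} and $M\le C\Omega$ we conclude that
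\[
\pm(G-G_1)\lesssim\mu',\qquad GMG\lesssim\mu'.
\]
By Lemma \ref{rates}, $S\mu'\lesssim\tau\eta+\tau^6\Gamma\le2\tau\eta$ on $\cT$, and
\begin{equation}\label{ratio}
S\mu/M\lesssim\tau^{-4},\ \tau,\ \tau^{10}\qquad\text{on }\ \cT\cap\cL,\ \ \cZ\setminus(\cT\cap\cL),\ \ \cF,
\end{equation}
respectively. So $\cS(\mu')\lesssim\tau M$ by \eqref{major}. Since $\cS$ preserves order, (ii) will follow once we show that
\[
\|M^{-1/2}(\cS(G_1)+K+\eta_0)M^{-1/2}\|\lesssim\tau .
\]
Split this matrix according to the three sets in \eqref{ratio}. We have $\pm\cS(G_1)\le C\,S\mu$, so \eqref{ratio} bounds all blocks except the first diagonal one and those between the first two sets. By Lemma \ref{synth} and Schur's test, the first diagonal block is $O(\tau^{60})$, and the other two are $\lesssim\eta/\sqrt{\eta\tau m}=\tau^{5/2}$. This proves (ii).

For (iii), Lemma \ref{rates} and $\omega^{-1}\le C\mu$ give $\sigma_Y^2\lesssim\tau^{10}$. Distinct shifts are orthogonal in the Hilbert--Schmidt norm, so
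\[
v_Y^2\le2\sup_qS(\{q\})\sum_k\frac1{\omega(k)\omega(k+q)} .
\]
After rounding, $S(\{q\})\lesssim N^{-40}\eta/h$. For $q$ in the support of $S$, the sum over $k$ is $\lesssim N^{40}/\Phi$ by Lemma \ref{app}(b). Hence $v_Y^2\lesssim\eta/(h\Phi)=\tau^{1010}$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec3}

We construct an approximate eigenfunction by a Birman--Schwinger count at the circle $\xi=0$; compare the estimates at positive density in \cite{FLLS}. The long waves in $V$ are not small in this count, so we first absorb them into phases along rays.

In this section $L=|\log\eps|$. We choose $\beta$ comparable to $\eps^{2/3}L^\nu$ with $2\pi/\beta\in\Z$, where $\nu$ is again a large constant. Put $\eta=\beta^2$ and $R=1/\eta$. We shall find $\psi\ne0$ with $\|(-\Delta+V-1)\psi\|\lesssim\eta\|\psi\|$, supported in the disc $|x|\le2C_1R$, where $C_1$ is an absolute constant. So we may assume that $V$ vanishes outside this disc. Put
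\[
\mathsf n=\eps^2R^2/\beta\le CL^{-3\nu}R,\qquad\text{so that }\|V\|_2^2/\beta\le C\mathsf n .
\]
All smooth cutoffs are taken from a Gevrey class, with Fourier transforms $O(e^{-|t|^{1/2}})$. Tails beyond $L^3$ times the natural scale are then smaller than every power of $\eps$, and we disregard them.

Let $\hat\phi$ be real, even and supported in $[-1,1]$, with $\sum_j\hat\phi(t-j)^2=1$. Put $g_n(y)=\beta^{1/2}\phi(\beta y-n)$. By the sampling theorem,
\begin{equation}\label{frame}
\sum_{n\in\Z}|g_n\rangle\langle g_n|=\hat\phi(D/\beta)^2,\qquad D=-i\partial .
\end{equation}
Split $V=V_<+V_>$ by a smooth Fourier cutoff, with spectra in $|q|\le2\beta$ and $|q|\ge\beta$. A \emph{ray} is a pair $\gamma=(e,n)$, where $e$ is one of the vectors $k_{j\beta}$. We write $t=x\cdot e$, $y=x\cdot e^\perp$ and $\gamma(t)=te+n\beta^{-1}e^\perp$. Let $V_\gamma(t)=V_<(\gamma(t))$, and let $S_\gamma$ be a real primitive of $V_\gamma/2$.

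Let $\cK$ be the direct sum, over all rays, of the spaces of $u_\gamma\in L^2(\R)$ with spectrum in $[-L^4\beta,L^4\beta]$. Define $T,E:\cK\to L^2(\R^2)$ by
\[
Tu=\sum_\gamma e^{it-iS_\gamma(t)}u_\gamma(t)g_n(y),\qquad Eu=\sum_\gamma(V-V_\gamma(t))\,e^{it-iS_\gamma(t)}u_\gamma(t)g_n(y).
\]
The function $S_\gamma$ is entire, with bounded imaginary part on $|{\rm Im}\,t|\le1/\beta$. So multiplication by $e^{\pm iS_\gamma}$ enlarges spectra by at most $L^3\beta$, up to a negligible error. Consequently the terms with different $e$ have boundedly overlapping spectra. Together with \eqref{frame} this gives $\|T\|\le C$, $\|E\|\le C\eps$ and
\begin{equation}\label{inter}
\|(-\Delta+V-1)T-2TD-E\|\lesssim\eta,\qquad\|\id_{|\xi|\le\beta}(1-TT^*)\|\le C\beta .
\end{equation}
Let $\omega=|D|+\eta$ on $\cK$, and let $K=\omega^{-1/2}T^*E\omega^{-1/2}$. The theorem is a consequence of the following lemma.

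\begin{lemma}\label{rank}
$K$ is the sum of an operator of rank $\lesssim\mathsf n$ and an operator whose squared Hilbert--Schmidt norm is $\lesssim\mathsf n$.
\end{lemma}
\begin{proof}
In the Fourier variables $\lambda,\lambda'$, the block $K_{\gamma'\gamma}$ has the kernel
\begin{equation}\label{kernel}
\frac1{2\pi\sqrt{\omega(\lambda)\omega(\lambda')}}\int(V-V_\gamma)\,g_n(y)g_{n'}(y')\,e^{i(S_{\gamma'}(t')-S_\gamma(t))}\,e^{i(1+\lambda)t-i(1+\lambda')t'}dx .
\end{equation}
The integral may be restricted to the set $Q$ of points with $|x|\le3C_1R$ which are within $L^3/\beta$ of both rays. For fixed $e,e'$ these sets have overlap $\lesssim1$. Let $\alpha=\max\{\beta,|e\wedge e'|\}$. Then $\int_Qg_n^2g_{n'}^2\le C/\alpha$. So if $V-V_\gamma$ is replaced by any function $F$, the Cauchy--Schwarz inequality bounds the squared Hilbert--Schmidt norm of \eqref{kernel} by
\begin{equation}\label{crude}
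\lesssim\alpha^{-1}\int_Q|F|^2 .
\end{equation}

\emph{Step 1: pairs with $e\cdot e'\le0$.} Here $V_\gamma$ drops out, and $V$ may be replaced by its smooth Fourier projection onto the disc of radius $L^5\beta$ about $e'-e$. For a given angle between $e$ and $e'$, each frequency lies in $\lesssim1$ of these discs. The sum of $1/\alpha$ over all angles is $\lesssim1/\beta$. By \eqref{crude} these blocks contribute $\lesssim\mathsf n$.

\emph{Step 2: the kernel without phases.} Let $K^0$ be given by \eqref{kernel} with $S_\gamma=S_{\gamma'}=0$, on the larger range $|\lambda|,|\lambda'|\le1/2$. We claim that $\|K^0\|_{\rm HS}^2\lesssim\mathsf n$. By \eqref{frame} and Lemma \ref{app}(b), the contribution of $V_>$ is at most
\[
C\int|\hat V_>(q)|^2\int_{|k|\le2}\frac{dk\,dq}{(|\xi(k)|+\eta)(|\xi(k+q)|+\eta)}\lesssim\|V\|_2^2/\beta .
\]
For $V_<-V_\gamma$, summation over $\gamma'$ gives $\lesssim\|\omega(D_t)^{-1/2}(V_<-V_\gamma)g_n\|_2^2$. We write $V_<-V_\gamma$ as an integral of $\partial_yV_<$ and sum over $n$ and $e$. The result is
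\begin{equation}\label{low}
\lesssim\frac1\beta\sum_e\int\frac{|q|^2|\hat V_<(q)|^2}{|q\cdot e|+\beta^2}\,dq\lesssim\frac1{\beta^2}\int|q|\,|\hat V_<(q)|^2dq\le C\mathsf n .
\end{equation}

\emph{Step 3: comparison of the phases.} For each dyadic $\alpha\in[\beta,1]$ choose directions $e_B$ at spacing $\alpha$. For each direction tile the plane by rectangles $B$ of length $1/(\alpha\beta)$ along $e_B$ and width $1/\beta$, with centers $x_B$. Write $\gamma\sim B$ if $|e-e_B|\le10\alpha$ and $\gamma$ meets the dilate $L^4B$. Each $B$ has $\lesssim\alpha/\beta$ such rays. To every pair with $e\cdot e'>0$ and $Q\ne\emptyset$ we can assign a rectangle of comparable $\alpha$ with $\gamma,\gamma'\sim B$ and $Q\subset L^4B$.

Let $S_B(s)$ be a primitive of $V_<(x_B+se_B)/2$. For $\gamma\sim B$ consider
\[
f(t)=S_\gamma(t)-S_B(t-x_B\cdot e)\qquad\text{on }\ I=\{|t-x_B\cdot e|\le L^5/(\alpha\beta)\}.
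\]
Decompose $V_<=\sum V_\mu$ smoothly over dyadic $\mu\ge100\alpha\beta$, where $|q\cdot e_B|$ is comparable to $\mu$ on the spectrum of $V_\mu$. The first piece also contains the lower frequencies. Correspondingly $f=\sum f_\mu+{\rm const}$. We let the first $f_\mu$ vanish at the center of $I$, and choose the others with frequencies comparable to $\mu$. On $3I$ the two lines are $\lesssim1/\beta$ apart, and $V_\mu$ has spectrum in $|q|\le2\beta$. Hence
\[
\mu^2\int_{2I}|f_\mu|^2\lesssim\int_{3I}|f_\mu'|^2\lesssim\frac1\beta\int_{L^7B}|\nabla V_\mu|^2 .
\]
We multiply each $f_\mu$ by a cutoff which equals $1$ on $I$ and is supported in $2I$. This gives a function $f_{\gamma B}$ on $\R$, equal to $f$ on $I$, with
\[
\|f_{\gamma B}\|_{\dot H^{1/2}}^2\lesssim\sum_\mu\frac1{\mu\beta}\int_{L^7B}|\nabla V_\mu|^2 .
\]
Summing as in \eqref{low}, we obtain
\begin{equation}\label{phases}
\sum_B\sum_{\gamma\sim B}\|f_{\gamma B}\|_{\dot H^{1/2}}^2\lesssim\sum_\alpha\frac\alpha{\beta^2}\sum_{e_B}\int\frac{|q|^2|\hat V_<(q)|^2}{|q\cdot e_B|+\alpha\beta}\,dq\lesssim\mathsf n .
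\end{equation}

\emph{Step 4: pairs with $e\cdot e'>0$.} On $Q$ we have $|(x-x_B)\cdot(e-e')|\lesssim\alpha/\beta$. So $S_{\gamma'}(t')-S_\gamma(t)$ differs from $f_{\gamma'B}(t')-f_{\gamma B}(t)$ by $\lesssim\eps\alpha/\beta$. There are at most $C\alpha/\beta^2$ pairs of directions at scale $\alpha$. By \eqref{crude}, replacing the first difference by the second therefore costs $\lesssim\eps^4R^2/\beta^4\le\mathsf n$ in squared Hilbert--Schmidt norm. After this replacement the block is
\[
U_{\gamma'B}^*K^0_{\gamma'\gamma}U_{\gamma B},\qquad U_{\gamma B}=\id_{|D|\le1/2}\,\omega^{1/2}e^{-if_{\gamma B}}\omega^{-1/2}.
\]
The cutoff at $1/2$ is harmless, since $f_{\gamma B}$ varies on scales of at least $c/\beta$.

We have $|\omega(\lambda)^{1/2}-\omega(\lambda')^{1/2}|^2\le|\lambda-\lambda'|$ and $\|e^{-if}\|_{\dot H^{1/2}}\le\|f\|_{\dot H^{1/2}}$. Hence $U_{\gamma B}$ differs from the contraction $\id_{|D|\le1/2}\,e^{-if_{\gamma B}}$ by an operator of Hilbert--Schmidt norm $\lesssim\|f_{\gamma B}\|_{\dot H^{1/2}}$. From the summand $\gamma$ of $\cK$ we remove all singular vectors of these differences whose singular value exceeds $1$. By \eqref{phases} we remove $\lesssim\mathsf n$ dimensions in total. On what remains, all $U_{\gamma B}$ have norm at most $2$, and Step 2 completes the proof.
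\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\cK_0\subset\cK$ consist of the vectors with $u_\gamma=c_\gamma\phi(\eta t)$, using only the rays with $e=k_{4j\beta}$, $0\le4j\beta\le\pi$, and $n\in n_0\Z$, $|n|\le\beta R$. The constant $n_0$ is so large that the corresponding $g_n$ form a Riesz sequence. Then $\dim\cK_0\ge cR$. Different directions have disjoint spectra, so for $u_0\in\cK_0$
\[
\|Tu_0\|\ge c\|u_0\|,\qquad\||x|\,Tu_0\|\le CR\|u_0\| .
\]
We fix $C_1$ so that at least half of $\|Tu_0\|^2$ comes from the disc $|x|\le C_1R$.

By Lemma \ref{rank}, $K=K_1+K_2$, where $\|K_1\|\le1/L$ and $K_2$ has rank $\lesssim\mathsf n$. For large $\nu$ this rank is less than $\dim\cK_0$. The operator $J=(2D-i\eta)\omega^{-1}$ and its inverse are bounded by absolute constants. So there is a unit vector $u_0\in\cK_0$ such that $f=(J+K_1)^{-1}J\omega^{1/2}u_0$ satisfies $K_2f=0$. For $u=\omega^{-1/2}f$ we get
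\[
(2D-i\eta+T^*E)u=(2D-i\eta)u_0,\qquad\|u-u_0\|\le C/L .
\]
In particular $\|(2D+T^*E)u\|\le C\eta$. Put
\[
\psi_0=Tu-\xi^{-1}\id_{|\xi|>\beta}(1-TT^*)Eu .
\]
The second term has norm $O(\eps/\beta)$, so $\psi_0=Tu_0+o(1)$. By \eqref{inter},
\[
\|(-\Delta+V-1)\psi_0\|\lesssim\eta+\eps\beta+\eps^2/\beta\le3\eta .
\]
Finally we multiply $\psi_0$ by a cutoff which equals $1$ for $|x|\le C_1R$ and vanishes for $|x|\ge2C_1R$. Its commutator with $\Delta$ contributes $O(1/R)=O(\eta)$. This gives the required $\psi$, and $\eta\le C\eps^{4/3}L^{2\nu}$.
\end{proof}

\appendix
\section{Estimates for intersecting circles}

\begin{lemma}\label{app}
Let $0<y\le1$. The constants below depend only on upper bounds for $B$ and for the momenta.
\begin{itemize}
\item[(a)] For $\alpha\in\R$ and $B>0$,
\[
\int_0^{2\pi}\frac{d\vartheta}{|\alpha+B\cos\vartheta|+y}\le\frac{C\log(2/y)}{\sqrt{|B^2-\alpha^2|+By}} .
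\]
\item[(b)] For $q\ne0$,
\[
\int_{|k|\le20}\frac{dk}{(|\xi(k)|+y)(|\xi(k+q)|+y)}\le\frac{C\log^2(2/y)}{|q|\sqrt{|2-|q||+y}} .
\]
\item[(c)] If $|\xi|\le z$ at the four points $k$, $k+q$, $k_1$, $k_1+q$, then
\[
\dist(k,\{k_1,-k_1-q\})\le C\min\big\{z/|q|+\sqrt z,\ z/|k_1\wedge q|\big\}.
\]
\item[(d)] For unit vectors $k,k_1,\ell$ we have $\sum_{\pm,\pm}\xi(k\pm k_1\pm\ell)^{-1}=0$ whenever the sum is defined.
\end{itemize}
\end{lemma}
\begin{proof}
We use the elementary inequality
\[
\int_{|u|\le C}\frac{du}{(|u|+y)|u-u_0|^{1/2}}\le\frac{C\log(2/y)}{\sqrt{|u_0|+y}} .
\]
Part (a) is trivial for $|\alpha|>2B$. Otherwise substitute $u=\alpha+B\cos\vartheta$ and apply the inequality with $u_0=\alpha\pm B$. For (b) use polar coordinates and (a). Here $|B^2-\alpha^2|=|\xi-\xi_+||\xi-\xi_-|$ with $\xi_\pm=|q|^2\pm2|q|$, and the same inequality applies to the integral over $\xi$.

In (c), the components of $k+q/2$ and $k_1+q/2$ along $q$ are $O(z/|q|)$, and their squared lengths agree up to $O(z)$. So their transverse components $t,t_1$ satisfy $|t^2-t_1^2|\le C(z+z^2/|q|^2)$. Since $|t_1|=|k_1\wedge q|/|q|$, both bounds follow; they are trivial if $z>|q|$.

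For (d), let $2x_1,2x_2,2x_3$ be the cyclic differences of the polar angles of the three vectors, so that $x_1+x_2+x_3=0$. Then $\xi(k+k_1+\ell)=8\cos x_1\cos x_2\cos x_3$. The other three denominators arise by replacing two of the cosines by sines and changing the sign. The sum multiplied by $8\prod_i\sin x_i\cos x_i$ is therefore $-\sin(x_1+x_2+x_3)=0$.
\end{proof}

\end{document}
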